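\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\def\R{{\mathbb R}}
\def\cA{{\mathcal A}}\def\cC{{\mathcal C}}\def\cE{{\mathcal E}}\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}\def\cH{{\mathcal H}}\def\cL{{\mathcal L}}\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}\def\cP{{\mathcal P}}\def\cR{{\mathcal R}}\def\cg{{\mathfrak g}}
\def\rd{{\rm d}}\def\pd{\partial}\def\db{\bar\partial}\def\Si{\Sigma}\def\Om{\Omega}
\def\ep{\varepsilon}\def\tr{{\rm tr}}\def\ind{{\rm ind}\,}
\def\End{{\rm End}_0\,}\def\Hom{{\rm Hom}}\def\coker{{\rm coker}\,}
\def\Pr{\noindent{\bf Proof:}\;}
\newcommand{\Prof}[1]{\noindent{\bf Proof of #1:}\;}
\newcommand{\QED}{\hspace*{\fill}$\Box$\medskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title{Anti-self-dual instantons with Lagrangian boundary conditions and the Fukaya category}
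\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify anti-self-dual instantons with Lagrangian boundary conditions on $S\times\Si$, where $\Si$ is a closed Riemann surface and $S$ is a Riemann surface with boundary and strip-like ends. For every product metric they correspond bijectively to holomorphic bundles. In particular, each holomorphic curve with Lagrangian boundary conditions in the moduli space $M$ of irreducible flat connections on $\Si$ comes from exactly one instanton with stable slices, and the two deformation theories agree. No adiabatic limit is taken.

For coprime rank and degree, every other instanton of finite energy arises from a holomorphic curve by elementary modifications, which raise the index by at least $4$. We deduce that, for generic Lagrangians, the $A_\infty$-operations that count instantons are equal to those of the Fukaya category of $M$. This establishes the passage from instantons to holomorphic curves in Salamon's approach to the Atiyah-Floer conjecture, with all higher products, for smooth moduli spaces of any rank.
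\end{abstract}

\section{Introduction}

The purpose of this paper is to solve the boundary value problem
\begin{equation}\label{bvp}
\left\{\begin{array}{l}
F_\Xi+*F_\Xi=0,\\
\Xi|_{\{z\}\times\Si}\in\cL_z\quad\forall z\in\pd S
\end{array}\right.
\end{equation}
for connections $\Xi$ on a product $S\times\Si$ of two Riemann surfaces. Here $\Si$ is closed, and $\cL_z$ is the set of flat connections on $\Si$ over a Lagrangian submanifold $L_z$ of the moduli space $M$.

Salamon \cite{Sa1} introduced this problem as a bridge between the two sides of the Atiyah-Floer conjecture \cite{A}. Wehrheim established its elliptic theory, energy quantization and removal of singularities \cite{W1,W2}; see also \cite{MW}. On this basis Salamon and Wehrheim constructed a Floer homology \cite{SW}. When $S$ is a strip, (\ref{bvp}) should recover the Lagrangian Floer complex in $M$. When $S$ is a disc with boundary punctures, it should recover the products, and hence the category which Donaldson and Fukaya attach to $\Si$. See \cite[Remarks~1.2, 1.3]{SW} and \cite{Fu2,W3}.

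The expected proof is an adiabatic limit in which $\Si$ shrinks. Without boundary conditions this limit was carried out for mapping tori by Dostoglou and Salamon \cite{DS}, and for their products by Salamon \cite{Sa2}. With boundary, there are a program of Duncan \cite{Du} for a related degeneration, a compactness theorem of Xu \cite{Xu}, and the abstract framework of \cite{BW}. Daemi, Fukaya and Lipyanskiy \cite{DFL} avoid the limit: they use a mixed equation to prove the conjecture for admissible ${\rm SO}(3)$-bundles. Wuebben \cite{Wu} shows that their isomorphism for framed homology respects cobordism maps. These results do not identify the moduli spaces of (\ref{bvp}).

We show that the metric need not degenerate at all. The answer has two parts.\\

\noindent{\bf Classification:} The solutions of (\ref{bvp}) are holomorphic bundles on $S\times\Si$, whatever the product metric. Those with stable slices are exactly the holomorphic curves in $M$.\\

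\noindent{\bf Equality of the $A_\infty$-structures:} If $M$ is smooth and the Lagrangians are generic, then unstable slices do not occur in the moduli spaces which define the products. The instanton counts and the polygon counts are therefore the same numbers.\\

The reason for the first part is that a stable bundle on $\Si$ has a unique flat metric. So, within one complex gauge orbit, the nonlocal boundary condition in (\ref{bvp}) is a Dirichlet condition on the Hermitian metric, and the following theorem applies.

\begin{thm}\label{thm D}{\bf (Dirichlet problem) \cite[Thm~1]{D3}}\\
Let $\cE$ be a holomorphic bundle, given by a $\db$-operator that is smooth up to the boundary, on a compact connected K\"ahler manifold with nonempty boundary. Every Hermitian metric over the boundary extends uniquely to a smooth metric $H$ with $\Lambda F_H=0$.
\end{thm}

For vortices with finite dimensional target, complex gauge transformations on bordered surfaces were used in this way by Woodward \cite{Wo} and Venugopalan \cite{V}. The holomorphic map defined by the slices of an instanton appears in Fukaya's work \cite{Fu1}.

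We now fix the notation. Let $\Si$ be a closed Riemann surface with a compatible metric. It may be disconnected, and its components have positive genus. Let $E\to\Si$ be a Hermitian bundle of rank $N\geq2$. All connections induce a fixed connection on $\det E$, and $F$ always denotes the trace-free part of the curvature. We write $\cg={\mathfrak{su}}(E)$, with inner product $-\tr(\xi\eta)$. The groups $\cG(\Si)$ and $\cG^c(\Si)$ consist of the sections of ${\rm SU}(E)$ and ${\rm SL}(E)$ modulo the centre. They are connected.

Let $M$ be the space of irreducible flat connections modulo $\cG(\Si)$. (Irreducibility and stability refer to each component of $\Si$.) By \cite{NS} this is the moduli space of stable bundles with fixed determinant. It is K\"ahler, with $\omega(\alpha,\beta)=\int_\Si\langle\alpha\wedge\beta\rangle$ and $J=*$. We speak of the {\bf coprime case} if the degree of $E$ on each component is prime to $N$. Then semistable bundles are stable, and $M$ is compact.

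A {\bf Lagrangian boundary condition} is a gauge invariant set $\cL$ of flat connections whose irreducible part is the preimage of a Lagrangian submanifold $L\subset M$. In the coprime case we require $L$ to be compact. For the trivial ${\rm SU}(2)$-bundle, the handle body conditions of \cite{W2} are examples.

Let $S$ be a compact connected Riemann surface with nonempty boundary, from which finitely many boundary points are removed. We choose any compatible metric for which each puncture has a neighbourhood isometric to a half strip $[0,\infty)\times[0,\ell]$, with holomorphic coordinate $s+it$. Each component of $\pd S$ carries a Lagrangian boundary condition. For each puncture $p$ we fix a point $x_p\in M$ at which the two adjacent Lagrangians meet transversely. On $X=S\times\Si$ we use the product metric and the pullback of $E$, and we consider three sets.

\begin{itemize}
\item $\cM(S)$ consists of the smooth solutions of (\ref{bvp}) whose slices $\Xi|_{\{z\}\times\Si}$ converge to $x_p$ as $z\to p$, in $\cC^\infty$ and up to gauge. We divide by $\cC^\infty(S,\cG(\Si))$.
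\item $\cH(S)$ consists of the connections with $F_\Xi^{0,2}=0$ that satisfy the boundary condition, and whose slices near $p$ are stable with classes in $M$ converging to $x_p$. We divide by those elements of $\cC^\infty(S,\cG^c(\Si))$ that are unitary over $\pd S$.
\item $\cN(S)$ consists of the holomorphic maps $u:S\to M$ with $u(z)\in L_z$ for $z\in\pd S$ and $u(z)\to x_p$ as $z\to p$.
\end{itemize}
The last two sets depend only on the complex structures. We call a connection {\bf exponentially convergent} if on each end, in some gauge, its difference from a flat representative of $x_p$ decays exponentially with all derivatives. The following is proven in section~\ref{dirichlet}.

\begin{thm}\label{thm A}{\bf (Kobayashi-Hitchin correspondence)}\\
For every rank, degree and metric, the natural map $\cM(S)\to\cH(S)$ is bijective. Every element of $\cM(S)$ is exponentially convergent.
\end{thm}

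Suppose that $\Xi\in\cM(S)$ has irreducible boundary slices. Its deformation complex is
\begin{equation}\label{def}
\Om^0(X,\cg)\xrightarrow{\ \rd_\Xi\ }\Om^1_\cL(X,\cg)\xrightarrow{\ \rd_\Xi^+\ }\Om^+(X,\cg).
\end{equation}
Here the forms are smooth with all derivatives $O(e^{-\delta s})$, for a fixed small $\delta>0$. The subscript $\cL$ means that the restriction to each boundary slice is tangent to $\cL_z$. We denote the cohomology by $H^i_\Xi$ and put $\ind\Xi=\dim H^1_\Xi-\dim H^2_\Xi$. For $u\in\cN(S)$ let $D_u$ be the Dolbeault operator of $u^*TM$ with boundary condition $u^*TL_z$. It is the linearization of the Cauchy-Riemann equation. The next two theorems are proven in sections~\ref{slices} and \ref{energy}.

\begin{thm}\label{thm B}{\bf (Instantons and holomorphic curves)}
\begin{enumerate}
\item[(i)] Taking the classes of the slices is a bijection $\Xi\mapsto u$ from the elements of $\cM(S)$ with only stable slices onto $\cN(S)$. There are natural isomorphisms
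$$H^1_\Xi\cong\ker D_u,\qquad H^2_\Xi\cong\coker D_u.$$
The second one matches the derivatives of the two equations under a compactly supported variation of the metric on $S$.
\item[(ii)] In the coprime case, every $\Xi\in\cM(S)$ has finitely many unstable slices, and the classes of the other slices extend to a curve $u\in\cN(S)$. The spaces $H^i_\Xi$ are finite dimensional, and
$$\ind\Xi=\ind D_u+4m,\qquad \tfrac12\int_X|F_\Xi|^2=\int_Su^*\omega+\frac{4\pi^2}N\,m$$
for an integer $m\geq0$ which vanishes if and only if all slices are stable.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm fin}{\bf (Finite energy)}\\
In the coprime case, assume that the two Lagrangians at each puncture are transverse. Then every smooth solution of (\ref{bvp}) with finite energy lies in $\cM(S)$ for some choice of the points $x_p$.
\end{thm}

For $k\geq2$ let $\cR_k$ be the moduli space of discs with $k+1$ boundary punctures. Choose any smooth family of metrics as above on these discs $S_r$, $r\in\cR_k$. For $k=1$ take a flat strip, discard the translation invariant solutions, and divide by translations. Given labels $L_0,\ldots,L_k$ of the sides and corners $\underline x=(x_0,\ldots,x_k)$, let $\cM^d(\underline x)$ be the set of pairs $(r,\Xi)$ with $\Xi\in\cM(S_r)$ and $\ind\Xi+k-2=d$. Define the set $\cN^d(\underline x)$ of holomorphic polygons in the same way. A solution is {\bf regular} if $H^2_\Xi$, respectively $\coker D_u$, is spanned by the derivatives of the equation along $\cR_k$. For $k\leq2$ this means that it vanishes.

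\begin{thm}\label{thm C}{\bf (Equality of the moduli spaces)}\\
In the coprime case, with $\dim M>0$, let a countable family of compact Lagrangians in $M$ be given. After arbitrarily $\cC^\infty$-small Hamiltonian isotopies they are pairwise transverse, and the following holds for all choices of the metrics.

For all $k\geq1$, all distinct members $L_0,\ldots,L_k$ of the family, all corners $\underline x$, and all $d\leq2$, the map $\Xi\mapsto u$ is a bijection $\cM^d(\underline x)\to\cN^d(\underline x)$. All elements of these sets are regular, and the sets are empty for $d<0$.
\end{thm}

Let $CF(L,L')$ be the ${\mathbb F}_2$-vector space with basis $L\cap L'$. Counting the points of $\cM^0(\underline x)$ and of $\cN^0(\underline x)$ defines maps
$$\mu^k_{\rm inst},\ \mu^k_{\rm symp}:\;CF(L_{k-1},L_k)\otimes\cdots\otimes CF(L_0,L_1)\to CF(L_0,L_k).$$

\begin{cor}\label{cor}{\bf (The instanton category is the Fukaya category)}\\
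Suppose in addition that the Lagrangians are monotone with minimal Maslov number at least $3$, for example simply connected. Then the sets $\cM^0(\underline x)$ are finite, the maps $\mu^k_{\rm inst}$ satisfy the $A_\infty$-relations, and
$$\mu^k_{\rm inst}=\mu^k_{\rm symp}\qquad\forall k\geq1.$$
\end{cor}

The family may contain infinitely many copies of each Lagrangian. Operations on sequences of distinct objects are then the data from which the Fukaya category is built in \cite{KS}. For $k=1$, $N=2$ and the compression bodies of a torus-summed Heegaard splitting of a closed $3$-manifold, the corollary and \cite{DFL} show that (\ref{bvp}) computes its framed instanton homology over ${\mathbb F}_2$.

\begin{rmk}\rm
Theorems~\ref{thm A} and \ref{thm B}~(i) cover the singular moduli space of the trivial bundle, but we do not prove theorem~\ref{thm C} in that case. Nor do we compare (\ref{bvp}) with the instanton homology of closed $3$-manifolds beyond the above use of \cite{DFL}. Theorem~\ref{thm B}~(i) identifies the orientation lines, so signs for polygons give signs for instantons. We do not compare these with any other convention.
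\end{rmk}

The correspondence requires the integrable complex structure of $M$, so we cannot obtain transversality by perturbing $J$. We perturb the Lagrangians instead, as Oh \cite{Oh} does for discs with injective boundary points. The difficulty is that a polygon need not have such points, see \cite{Laz}. In section~\ref{transversality} we show that it does if no arc in the Lagrangians lies in the interior of a holomorphic curve, and that this condition is generic. The result is the following.

\begin{lem}\label{lem T}{\bf (Transversality)}\\
Let a countable family of compact Lagrangians in a compact K\"ahler manifold of complex dimension $n\geq2$ be given. For a residual set of small Hamiltonian perturbations they are pairwise transverse, no three of them meet, and every nonconstant holomorphic polygon with $k\geq1$ and distinct labels is regular.
\end{lem}

\section{The Dirichlet problem}\label{dirichlet}

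This section proves theorem~\ref{thm A}. In a holomorphic coordinate $s+it$ on $S$ we write $\Xi=A+\Phi\,\rd s+\Psi\,\rd t$, and
$$B_s=\pd_sA-\rd_A\Phi,\qquad B_t=\pd_tA-\rd_A\Psi.$$
Anti-self-duality consists of $\Lambda F_\Xi=0$ and $F_\Xi^{0,2}=0$. The latter equation reads $B_s+*B_t=0$, and it says that $\cE=(E,\db_\Xi)$ is a holomorphic bundle. Complex gauge transformations act by $\db_{g\cdot\Xi}=g\,\db_\Xi\, g^{-1}$. The connection $g\cdot\Xi$ is isomorphic to the Chern connection of the metric $H=g^*g$ on $\cE$, whose trace-free curvature we denote by $F_H$. We first describe the connections with flat slices.

\begin{lem}\label{lem lift}
Let $U\subset S$ be open and consider connections on $U\times\Si$ with $F^{0,2}=0$.
\begin{enumerate}
\item[(i)] If the slices of $\Xi$ are stable, there is a unique smooth family $g:U\to\cG^c(\Si)$ of positive Hermitian sections such that $g\cdot\Xi$ has flat slices.
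\item[(ii)] Gauge classes of connections with flat irreducible slices correspond bijectively to holomorphic maps $u:U\to M$.
\item[(iii)] If $U$ is an end and $u$ satisfies the boundary conditions and converges to $x_p$, then the corresponding connection is exponentially convergent.
\end{enumerate}
\end{lem}
\Pr
On each slice (i) is the theorem of Narasimhan and Seshadri. The section $g$ depends smoothly on the slice by the implicit function theorem, because $\rd_A^*\rd_A$ is invertible for irreducible $A$.

For flat slices, the Bianchi identity shows that $B_s$ and $B_t$ are closed. They represent $\pd_su$ and $\pd_tu$. So $B_s+*B_t=0$ holds if and only if both forms are harmonic and $u$ is holomorphic. A given map $u$ lifts to a family $A$ of flat connections, since $\cG(\Si)$ is connected and $U$ has the homotopy type of a graph. The lift is unique up to gauge, since the action is free. The equations $\rd_A^*B_s=\rd_A^*B_t=0$ then determine $\Phi$ and $\Psi$. This proves (ii).

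In (iii), uniform convergence of $u$ implies convergence of its derivatives by elliptic regularity, and then exponential convergence by \cite{RS}. Now construct $A$ from a smooth local section over a neighbourhood of $x_p$.
\QED

Two metrics $H,K$ on $\cE$ with the same determinant are compared by
$$\rho(H,K)=\log\bigl(\tfrac1N\tr(K^{-1}H)\bigr)\geq0.$$
A bound on $\rho$ bounds each metric by the other, and $\rho\to0$ means $K^{-1}H\to1$. With the positive Laplacian $\Delta$ one has \cite[Lemma~3.1]{Si}
\begin{equation}\label{simpson}
\Delta\rho(H,K)\leq c\bigl(|\Lambda F_H|_H+|\Lambda F_K|_K\bigr).
\end{equation}
We will compare $\rho$ with the following barriers. For $0<\delta<\kappa<\pi/\ell$ the functions
\begin{equation}\label{barrier}
b_\pm=e^{\pm\delta s}\cos\kappa(t-\ell/2)
\end{equation}
on an end are comparable to $e^{\pm\delta s}$ and satisfy $\Delta b_\pm=(\kappa^2-\delta^2)b_\pm$. Let $f>0$ be a smooth function on $S$ which equals $e^{-\delta s}$ on the ends, and let $w\geq0$ be its Green potential with Dirichlet boundary condition. Then $\Delta w=f$, and $w=O(e^{-\delta s})$ by comparison with $b_-$.

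\begin{lem}\label{lem reg}
\begin{enumerate}
\item[(i)] Let $\Xi^\nu$ be a $\cC^\infty$-bounded sequence on an open subset of $X$. Suppose that $H^\nu$ solves $\Lambda F_{H^\nu}=0$ on $(E,\db_{\Xi^\nu})$, equals $1$ on $\pd X$, and converges uniformly to a positive definite limit. Then $H^\nu$ is $\cC^\infty$-bounded on compact subsets, up to the boundary.
\item[(ii)] Let $\Xi$ be exponentially convergent on an end. If $H$ solves $\Lambda F_H=0$, equals $1$ on $\pd X$, and $H-1$ decays exponentially, then so do all its derivatives.
\end{enumerate}
\end{lem}
\Pr
Since $F_H=F_\Xi+\db_\Xi(H^{-1}\pd_\Xi H)$, the equation has the form $\nabla^*\nabla H=q(H,\nabla H)$ with $q$ at most quadratic in $\nabla H$. Suppose that the gradients are unbounded on a compact set. Select points by Hofer's lemma and rescale. This gives solutions on a unit ball, possibly cut by the boundary, with $|\nabla H^\nu|\leq2$ and with $|\nabla H^\nu|=1$ at the centre. Their Laplacians are bounded, so the $W^{2,p}$-estimate for the Dirichlet problem gives a $\cC^1$-convergent subsequence. The limit is constant, since the original sequence is equicontinuous. This is a contradiction. So the gradients are bounded, and elliptic bootstrapping proves (i).

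For (ii), apply (i) to translates to see that all derivatives of $H$ are bounded. Then use $\|H-1\|_{\cC^j}^2\leq C\|H-1\|_{\cC^0}\|H-1\|_{\cC^{2j}}$ on pieces of unit length.
\QED

\Prof{theorem~\ref{thm A}}
Stability is an open condition and the class in $M$ depends continuously on the slice. So the map $\cM(S)\to\cH(S)$ is defined.

Let $\Xi$ represent an element of $\cH(S)$. Apply lemma~\ref{lem lift}~(i) on the ends. The resulting $g$ equals $1$ over the boundary, where the slices are already flat. After cutting off $\log g$ we may thus assume that $\Xi$ has flat slices near the punctures. By lemma~\ref{lem lift}~(iii) it is then exponentially convergent. In particular $|\Lambda F_\Xi|\leq Cf$ for small $\delta$.

Exhaust $S$ by compact surfaces $S_R$ with smooth boundary, where $S_R$ contains $\{s\leq R\}$ and misses $\{s>R+1\}$. Theorem~\ref{thm D} gives metrics $H_R$ on $S_R\times\Si$ with $\Lambda F_{H_R}=0$ and boundary value $1$. We rescale them to have determinant $1$, which changes neither the trace-free curvature nor the boundary value. By (\ref{simpson}) and the maximum principle,
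\begin{equation}\label{C0}
\rho(H_R,1)\leq Cw.
\end{equation}
For $R'>R+1$ the function $\rho(H_{R'},H_R)$ is subharmonic on $S_R\times\Si$. It vanishes over $\pd S$, and by (\ref{C0}) it is $O(e^{-\delta R})$ on the rest of the boundary. So $H_R$ converges uniformly on compact sets, and by lemma~\ref{lem reg} in $\cC^\infty_{\rm loc}$.

The limit $H$ satisfies $\Lambda F_H=0$, equals $1$ over $\pd S$, and obeys (\ref{C0}). By lemma~\ref{lem reg}~(ii), $H-1$ decays exponentially with all derivatives. Hence $H^{1/2}\cdot\Xi$ is an exponentially convergent instanton with the same boundary slices as $\Xi$. This proves surjectivity.

Now let $\Xi$ and $g\cdot\Xi$ both represent elements of $\cM(S)$, with $g$ unitary over $\pd S$. Then $\rho(g^*g,1)$ is subharmonic and vanishes on $\pd X$. At a puncture the slices of both connections converge to an irreducible flat connection. The flat metric of a stable slice depends continuously on the slice, so both $1$ and $g^*g$ are asymptotic to it. Thus $\rho(g^*g,1)\to0$ on the ends. By the maximum principle it vanishes, so $g$ is unitary. This proves injectivity, and it follows that every instanton is one of those constructed above.
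\QED

\section{Stable and unstable slices}\label{slices}

In this section we prove theorem~\ref{thm B}, except for the energy identity. Let $\Xi\in\cM(S)$ have irreducible boundary slices, and let $\End\cE$ be the bundle of trace-free endomorphisms. For a stable slice $\cE_z$, the tangent space to $M$ is $H^{0,1}(\Si,\End\cE_z)$. We will compare (\ref{def}) with the complex
$$\cC(\cF):\qquad\Om^{0,0}(X,\cF)\xrightarrow{\ \db\ }\Om^{0,1}_L(X,\cF)\xrightarrow{\ \db\ }\Om^{0,2}(X,\cF)$$
for $\cF=\End\cE$. The forms decay as in (\ref{def}). The subscript $L$ means that the Dolbeault class of the restriction to each boundary slice is tangent to $L_z$. The definition makes sense for every holomorphic bundle $\cF$ that is identified with $\End\cE$ outside a compact subset of the interior.

\begin{lem}\label{lem dolb}
The complexes (\ref{def}) and $\cC(\End\cE)$ have the same cohomology, and $H^0=0$. The isomorphisms are induced by taking $(0,1)$- and $(0,2)$-parts.
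\end{lem}
\Pr
Identify $\Om^{0,1}(X,\End\cE)$ with $\Om^1(X,\cg)$, and let $I$ denote multiplication by $i$. For $\zeta,\xi\in\Om^0(X,\cg)$ the form $\db(\zeta+i\xi)$ becomes $\rd_\Xi\zeta+I\rd_\Xi\xi$. For $a\in\Om^{0,1}_L$ with slice component $\alpha$ put
$$\lambda(a)=\bigl(\Lambda\rd_\Xi a,\ *\rd_A\alpha|_{\pd X}\bigr)\in\Om^0(X,\cg)\oplus\Om^0(\pd X,\cg).$$
The second entry vanishes if and only if $a\in\Om^1_\cL$. We have $\lambda(\rd_\Xi\zeta)=0$, since $\Lambda F_\Xi=0$ and the boundary slices are flat. Moreover
$$\lambda(I\rd_\Xi\xi)=-\bigl(\rd_\Xi^*\rd_\Xi\xi,\ \rd_A^*\rd_A\xi|_{\pd X}\bigr).$$
This is a bijective function of $\xi$. Indeed, $\rd_A^*\rd_A$ is invertible on the boundary slices, uniformly on the ends, so the second entry prescribes the boundary value of $\xi$. The remaining Dirichlet problem has a unique decaying solution. This follows by exhaustion from Kato's inequality $\Delta|\xi|\leq|\rd_\Xi^*\rd_\Xi\xi|$, the barrier $w$, and Schauder estimates.

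So $\Om^{0,1}_L=\ker\lambda\oplus I\rd_\Xi\Om^0$, and $\db$ vanishes on the second summand. Recall that $\rd_\Xi^+a$ has the two components $\Lambda\rd_\Xi a$ and $\db a$. Both first cohomology groups are therefore $(\ker\lambda\cap\ker\db)/\rd_\Xi\Om^0$. Adding a form $I\rd_\Xi\xi$ to $a\in\Om^{0,1}_L$, we can place it in $\Om^1_\cL$ and prescribe $\Lambda\rd_\Xi a$ without changing $\db a$. So both second cohomology groups are $\Om^{0,2}/\db\,\Om^{0,1}_L$. Finally, if $\db(\zeta+i\xi)=0$, then $\xi=0$ by the above, and $\zeta=0$ by irreducibility.
\QED

\begin{lem}\label{lem fibre}
Let $\cE'$ be a holomorphic bundle with stable slices in $M$ which agrees with $\cE$ outside a compact subset of the interior, and let $u:S\to M$ classify its slices. Then $\cC(\End\cE')$ has cohomology $0$, $\ker D_u$, $\coker D_u$.
\end{lem}
\Pr
Split $\db=\db_S+\db_\Si$, where the two operators anticommute. Consider the subcomplex of forms on $S$ with values in
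$$\Om^{0,0}(\Si,\End\cE'_z)\xrightarrow{\ \db_\Si\ }{\rm im}\,\db_\Si.$$
The boundary condition imposes nothing on it. By stability the displayed map is bijective. Its inverse depends smoothly on $z$ and converges on the ends, so the subcomplex is acyclic. The quotient is the Dolbeault complex on $S$ of the bundle with fibres $H^{0,1}(\Si,\End\cE'_z)$. The Kodaira-Spencer map identifies this bundle holomorphically with $u^*TM$, and the boundary condition with $u^*TL_z$. So the quotient is $D_u$, whose kernel and cokernel are unchanged by a small exponential weight.
\QED

\Prof{theorem~\ref{thm B}~(i)}
By lemma~\ref{lem lift}, the elements of $\cH(S)$ with stable slices correspond bijectively to $\cN(S)$. Here the complex gauge transformation of lemma~\ref{lem lift}~(i) is the identity over $\pd S$. Theorem~\ref{thm A} now gives the bijection, and lemmas~\ref{lem dolb} and \ref{lem fibre} give the isomorphisms.

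Let the metric on $S$ vary, with variation $\dot j$ of the complex structure. By lemma~\ref{lem dolb} only the derivative of $F^{0,2}$ contributes to $H^2_\Xi$. With $B=B_s\rd s+B_t\rd t$, this part of the equation is $B+*B\circ j=0$, and its derivative is $*B\circ\dot j$. The slicewise Dolbeault class of $B$ is $\rd u$. So the quotient map of lemma~\ref{lem fibre} sends this derivative to $J\rd u\circ\dot j$, which is the derivative of $\rd u+J\rd u\circ j$.
\QED

From now on we are in the coprime case. The unstable slices are removed by Langton's elementary modifications \cite{Lan}. To see that the process stops, we use Faltings' criterion \cite{Fa}: a bundle $W$ on a connected curve is semistable if and only if $H^0(W\otimes V)=H^1(W\otimes V)=0$ for some bundle $V\neq0$.

Let $\cE_z$ be unstable, on one component of $\Si$, and choose an exact sequence $0\to K\to\cE_z\to Q\to0$ of bundles in which $K$ has larger slope than $Q$. The {\bf modification} is the locally free sheaf $\cE'=\ker(\cE\to\iota_*Q)$, where $\iota$ is the inclusion of the slice. Its {\bf weight} is the integer $\deg\Hom(Q,K)\geq1$.

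\begin{lem}\label{lem langton}
Let $\Xi$ be any smooth solution of (\ref{bvp}). Then the points $z$ with unstable slice form a discrete closed subset of $S\setminus\pd S$, with no accumulation point on $\pd S$. At each of them, finitely many modifications make the slice stable.
\end{lem}
\Pr
We can treat the components of $\Si$ separately. The slices near $\pd S$ are stable. Choose $V$ for one of them and let $\pi:X\to S$ be the projection. Over the interior of $S$ the sheaf $\pi_*(\cE\otimes V)$ vanishes, and $R^1\pi_*(\cE\otimes V)$ is a coherent torsion sheaf. Outside its discrete support the slices are stable. Let $l(\cE)$ be its length at $z$. The long exact sequence of a modification gives
$$l(\cE')=l(\cE)+\chi(Q\otimes V).$$
Since $\chi(\cE_z\otimes V)=0$ and $Q$ has smaller slope than $\cE_z$, we have $\chi(Q\otimes V)<0$. So at most $l(\cE)$ modifications are possible.
\QED

We denote the resulting bundle by $\cE^{\rm st}$. It agrees with $\cE$ away from the unstable slices, and its slices define a holomorphic map $u:S\to M$. Let $m_z$ be the sum of the weights used at $z$.

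For a single modification, let $\cP\subset\End\cE$ consist of the endomorphisms whose restriction to the slice preserves $K$. This is also the subsheaf of $\End\cE'$ preserving the subbundle $Q\subset\cE'_z$, which has quotient $K$. It is locally free, and there are exact sequences
\begin{equation}\label{hecke}
\begin{aligned}
&0\to\cP\to\End\cE\to\iota_*\Hom(K,Q)\to0,\\
&0\to\cP\to\End\cE'\to\iota_*\Hom(Q,K)\to0.
\end{aligned}
\end{equation}
To check this, locally write $\cE=\tilde K\oplus\tilde Q$ and $\cE'=\tilde K\oplus\zeta\tilde Q$, where $\zeta$ is a coordinate on $S$ centred at $z$.\\

\Prof{the index formula in theorem~\ref{thm B}~(ii)}
For $\Xi\in\cM(S)$ the slices near the punctures are stable. So there are finitely many unstable slices, and $u\in\cN(S)$. Put $m=\sum_zm_z$.

The quotient complex $\cC(\End\cE)/\cC(\cP)$ depends only on a neighbourhood of the slice. By Dolbeault's theorem and (\ref{hecke}), its cohomology is $H^*(\Si,\Hom(K,Q))$. In the same way, $\cC(\End\cE')/\cC(\cP)$ has cohomology $H^*(\Si,\Hom(Q,K))$. Hence $\cC(\End\cE)$ has finite dimensional cohomology if $\cC(\End\cE')$ does. The real Euler characteristics satisfy
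\begin{align*}
\chi\bigl(\cC(\End\cE')\bigr)-\chi\bigl(\cC(\End\cE)\bigr)
&=2\chi(\Hom(Q,K))-2\chi(\Hom(K,Q))\\
&=4\deg\Hom(Q,K)
\end{align*}
by Riemann-Roch on $\Si$. Sum over all modifications. By lemmas~\ref{lem dolb} and \ref{lem fibre}, the Euler characteristic is $-\ind\Xi$ for $\cE$ and $-\ind D_u$ for $\cE^{\rm st}$. This gives $\ind\Xi=\ind D_u+4m$.
\QED

\begin{rmk}\rm
The bound $d\leq2$ in theorem~\ref{thm C} is sharp. Let $N=2$, let $\Si$ have genus $2$, and let $E$ have degree $1$. By Nagata's bound on maximal subbundles, the stable bundle $x\in L_0\cap L_1$ has a line bundle $K$ of degree $1$ as a quotient. Take the constant family $x$ over the strip, and form the kernel of its map onto $\iota_*K$ at an interior point. This bundle has one unstable slice, and $m=1$. By theorem~\ref{thm A} it carries an instanton, which lies in $\cM^3(x,x)$ and has constant $u$.
\end{rmk}

\section{The energy identity}\label{energy}

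This section completes the proof of theorem~\ref{thm B} and proves theorem~\ref{thm fin}. We stay in the coprime case and let $\Xi$ be any smooth solution of (\ref{bvp}). Let $u$ and $m_z$ be as in section~\ref{slices}.

For a metric $H$ consider the $2$-form $e_H=\frac12\int_\Si\tr(F_H\wedge F_H)$ on $S$. For the given metric $H$ of the instanton we write $e_\Xi$, and this is the energy density $\frac12\|F_\Xi\|^2_{L^2(\Si)}\,{\rm dvol}_S$. Let $H_0$ be a metric on $\cE^{\rm st}$ with flat slices. Then $e_{H_0}=\omega(B_s,B_t)\,\rd s\wedge\rd t=u^*\omega$. Away from the unstable slices we can write $H=H_0e^\sigma$, up to a scalar, with $\sigma$ trace-free. The two densities are related as follows.

\begin{lem}\label{lem psi}
There is a function $\psi\geq0$ on $S$, smooth except for logarithmic poles at the unstable slices, which vanishes together with $\rd\psi$ on $\pd S$ and satisfies
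\begin{equation}\label{psi}
\rd*\rd\psi=e_\Xi-u^*\omega-\frac{4\pi^2}N\sum_zm_z\delta_z,
\qquad\|\sigma(z)\|_{L^1(\Si)}\leq C\bigl(1+\psi(z)\bigr).
\end{equation}
\end{lem}
\Pr
Let $\psi(z)$ be Donaldson's functional of the two metrics on the slice $\cE_z$. It is the integral over $\Si$ of the Bott-Chern form which transgresses $\tr(F\wedge F)$, see \cite[\S1]{D1}. Integration over the fibre commutes with $\pd$ and $\db$. So, with the appropriate positive normalization, $\rd*\rd\psi=e_H-e_{H_0}$ wherever both metrics are smooth.

Since $H_0$ is flat on the slice, Donaldson's formula \cite{D2} reads
$$\psi=c\int_\Si\sum_{a,b}|(\db\sigma)_{ab}|^2\,p(\lambda_a-\lambda_b),\qquad p(\lambda)=\frac{e^\lambda-\lambda-1}{\lambda^2},$$
where the $\lambda_a$ are the eigenvalues of $\sigma$. Thus $\psi\geq0$. On $\pd S$ we have $\sigma=0$, so $\psi$ vanishes there to second order. From $p(\lambda)\geq c/(1+|\lambda|)$ and the Cauchy-Schwarz inequality we obtain
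$$\|\rd_A\sigma\|_{L^1}^2\leq C\psi\,(1+\|\sigma\|_{L^1}),$$
where $A$ is the flat connection. It is irreducible and varies in the compact space $M$. So $\|\sigma\|_{L^1}\leq C\|\rd_A\sigma\|_{L^1}$, which gives the inequality in (\ref{psi}).

Near an unstable slice, $\psi$ is nonnegative and $\rd*\rd\psi$ extends smoothly. By B\^ocher's theorem $\psi$ has at most a logarithmic pole. To compute its mass, choose a small disc $D$ around $z$ and a smooth metric $H'$ on $\cE^{\rm st}$ which equals $H$ near $\pd D\times\Si$. Then $\int_{\pd D}*\rd\psi=\int_D(e_{H'}-u^*\omega)$, so the mass is $\int_D(e_{H'}-e_\Xi)$.

The Chern-Weil form of ${\rm ch}_2(\End\cE)$ has fibre integral $-\frac N{2\pi^2}e_H$. The slice has trivial normal bundle, so ${\rm ch}_2(\iota_*W)=\deg W$. By (\ref{hecke}), a modification thus raises ${\rm ch}_2(\End\cE)$, relative to $\pd D\times\Si$, by twice its weight. Hence $\int_D(e_\Xi-e_{H'})=\frac{4\pi^2}Nm_z$.
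\QED

\Prof{the energy identity in theorem~\ref{thm B}~(ii)}
For $\Xi\in\cM(S)$ the section $\sigma$ decays exponentially with all derivatives, and hence so does $\rd\psi$. Now integrate (\ref{psi}) over $S$.
\QED

\Prof{theorem~\ref{thm fin}}
On an end put $h(s)=\int_0^\ell\psi(s,t)\,\rd t\geq0$, and let $\ep(s)$ be the energy of $\Xi$ beyond $s$. Since $\pd_t\psi=0$ on the boundary, (\ref{psi}) gives
$$(h'+\ep)'=-\nu,$$
where $\nu\geq0$ is the pushforward to the $s$-axis of $u^*\omega+\frac{4\pi^2}N\sum m_z\delta_z$. If $h'+\ep$ were negative somewhere, then $h$ would eventually be negative. So $\nu$ has finite mass, and $h(s)\leq C(1+s)$.

It follows that there are finitely many unstable slices and that $u$ has finite energy. By \cite{RS}, $u$ converges to an intersection point $x_p$. By lemma~\ref{lem lift}, the connection of $H_0$ is exponentially convergent.

Beyond the last unstable slice, normalize $H_0$ to have the determinant of $H$ and put $\rho=\rho(H,H_0)$. This function vanishes on $\pd X$, and $\Delta\rho\leq Ce^{-\delta s}$ by (\ref{simpson}). Since $\rho\leq C|\sigma|$, its integral over $[s,s+1]\times[0,\ell]\times\Si$ is $O(1+s)$. Extend $\rho$ by zero across the boundary, which preserves the differential inequality. The mean value inequality then gives $\rho\leq C(1+s)$ pointwise.

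The maximum principle with the functions (\ref{barrier}) now yields $\rho\leq Cb_-+\eta\, b_+$ for every $\eta>0$, with $C$ independent of $\eta$. So $\rho$ decays exponentially. By lemma~\ref{lem reg}~(ii), $\Xi$ is exponentially convergent.
\QED

\section{Transversality}\label{transversality}

We first deduce theorem~\ref{thm C} and its corollary from lemma~\ref{lem T}, and then prove the lemma.\\

\Prof{theorem~\ref{thm C}}
Since $\dim M>0$, its complex dimension is at least $N^2-1\geq3$. Choose the Lagrangians as in lemma~\ref{lem T}. This involves only the complex structure of $\Si$, not the metrics. Every nonconstant polygon is regular, so it satisfies $\ind D_u+k-2\geq0$. (For $k=1$ the kernel contains $\pd_su$.) Since no three Lagrangians meet, constant polygons occur only for $k=1$, and they have index $0$. So $\ind D_u+k-2\geq-1$ for all polygons.

By theorem~\ref{thm B}~(ii), an instanton with an unstable slice therefore has $\ind\Xi+k-2\geq3$. Thus for $d\leq2$ all elements of $\cM^d(\underline x)$ have stable slices. Theorem~\ref{thm B}~(i), applied to each $S_r$, gives the bijection and the regularity. For $k=1$ the bijection commutes with translations, and constant strips correspond to flat connections.
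\QED

\Prof{corollary~\ref{cor}}
The manifold $M$ is simply connected and monotone with minimal Chern number $2$, see \cite{WW}. So the polygons in $\cN^d(\underline x)$ have bounded area, and a disc or sphere bubble lowers $d$ by at least $3$. For $d\leq1$ this would leave a polygon with $\ind D_u+k-2\leq-2$ among the components of a limit, which we have just excluded. Hence Gromov compactness and gluing for regular polygons show, as in \cite{Se}, that $\cN^0(\underline x)$ is finite and that the $\mu^k_{\rm symp}$ satisfy the $A_\infty$-relations. Theorem~\ref{thm C} transfers both statements to instantons.
\QED

For the rest of this section $M$ is any compact K\"ahler manifold of complex dimension $n\geq2$. We call a Lagrangian {\bf arc-free} if none of its embedded arcs lies in a holomorphically embedded open disc. The perturbations of a Lagrangian $L$ are the graphs $L_f$ of $\rd f$ in a Weinstein neighbourhood, where $f$ ranges over an open neighbourhood of $0$ in $\cC^\infty(L)$.

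\begin{lem}\label{lem arc}
For a residual set of functions $f$, the Lagrangian $L_f$ is arc-free.
\end{lem}
\Pr
Cover the Weinstein neighbourhood by finitely many cotangent charts $(x,y)$, in which $L_f=\{y=\nabla f(x)\}$. Consider the holomorphic immersions of the closed unit disc into one chart which extend to the disc of radius $2$. By Montel's theorem they form a countable union of $\cC^\infty$-compact sets $K$.

Let $Z_K$ be the set of $f$ such that, for some $c\in K$, the set $c^{-1}(L_f)$ contains a compact connected set joining $0$ to the unit circle. Each $Z_K$ is closed, and if $L_f$ is not arc-free then $f$ lies in one of them. So it suffices to show that $Z_K$ has no interior. Suppose that it contains a neighbourhood of $f$. Replacing $y$ by $y-\nabla f(x)$, we may assume $f=0$.

Choose a smooth periodic function $\varphi$ on $\R^n$ with the following property:
\begin{equation}\label{phi}
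\forall x_0\in\R^n\ \ \forall v,w\in\R^n\setminus\{0\}\ \ \exists j\geq1:\qquad\pd_v^j\pd_w\varphi(x_0)\neq0.
\end{equation}
It exists by jet transversality. Indeed, vanishing for $j=1,\ldots,3n$ imposes $3n$ independent conditions on the jet, while $(x_0,[v],[w])$ varies in dimension $3n-2$.

Let $f_\nu=\nu^{-q-1}\varphi(\nu x)$, cut off away from the images of the discs in $K$. Then $f_\nu\to0$ in $\cC^q$. So for a suitable $q\geq2$ we have $f_\nu\in Z_K$ for all large $\nu$. We obtain discs $c_\nu$ and connected sets $\Gamma_\nu$ on which
\begin{equation}\label{osc}
y=\ep_\nu\nabla\varphi(\nu x),\qquad\ep_\nu=\nu^{-q}.
\end{equation}
After passing to a subsequence, $c_\nu\to c$, the sets $\Gamma_\nu$ converge, and $\nu\, x(c_\nu(0))\to x_0$ modulo the periods of $\varphi$.

The differential of $y\circ c$ at $0$ has rank $1$. It is nonzero because a complex line is not isotropic, and it is not injective because $0$ is not an isolated zero. Choose vectors $w_1$ and $w\neq0$ such that $\langle w_1,y\circ c\rangle$ has nonzero differential at $0$ and $\langle w,y\circ c\rangle$ has zero differential. Let $\sigma$ be a linear function on the disc which is nonzero on the kernel of $\rd(y\circ c)(0)$, and let $\tau=\langle w_1,y\circ c_\nu\rangle$. Then $(\sigma,\tau)$ are coordinates near $0$, with bounds independent of $\nu$. The limit $v$ of $\pd_\sigma(x\circ c_\nu)(0)$ is nonzero, since $c$ is an immersion.

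On $\Gamma_\nu$ we have $\tau=O(\ep_\nu)$. By connectedness, after possibly changing the sign of $\sigma$, the set $\Gamma_\nu$ contains a point over each $\sigma$ in a fixed interval $[0,\sigma_0]$. At such a point with $\sigma=r/\nu$ and $r$ bounded, we have
$$\nu x=x_0+rv+o(1)\ \text{ modulo periods},\qquad\langle w,y\rangle=g_\nu(r/\nu)+o(\ep_\nu),$$
where $g_\nu(\sigma)=\langle w,y\circ c_\nu\rangle(\sigma,0)$. So by (\ref{osc}),
$$\ep_\nu^{-1}g_\nu(r/\nu)\;\longrightarrow\;\pd_w\varphi(x_0+rv)$$
locally uniformly in $r\geq0$. The functions $g_\nu$ are bounded in $\cC^\infty$, so the derivative of order $q+1$ of the left hand side is $O(1/\nu)$. Hence the limit is a polynomial in $r$. It is bounded and therefore constant, in contradiction to (\ref{phi}).
\QED

Let $\gamma:\R\to L_0$ be the restriction of a polygon to its side with label $L_0$. We call $s\in\R$ an {\bf injective point} if $\gamma'(s)\neq0$ and the value $\gamma(s)$ is attained nowhere else on $[-\infty,\infty]$. This is an open condition.

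\begin{lem}\label{lem inj}
Let $L_0,\ldots,L_k$, $k\geq1$, be arc-free and pairwise transverse. Then every nonconstant holomorphic polygon $u$ with these labels has an injective point.
\end{lem}
\Pr
The map $u$ extends continuously to the closed disc. By the boundary uniqueness theorem for holomorphic functions, each of its fibres meets the boundary in a set of measure zero.

\medskip\noindent{\bf Step 1:} {\it In the interior, the analytic set $\{(z,z')\,|\,u(z)=u(z')\}$ has no irreducible component $C$ of dimension one other than the diagonal.}

Suppose it has one. The fibres of $u$ in the interior are discrete, so the two projections of $C$ are open maps on its normalization. We claim that they are proper. Otherwise, by symmetry, there are $(z_\nu,z'_\nu)\in C$ converging to $(z,z')$ with $z$ in the interior and $z'$ on the boundary, possibly at a puncture.

Near $u(z)$ the image of a small disc around $z$ is an analytic curve $V$, cut out by finitely many holomorphic functions. Their compositions with $u$ are defined on a half disc around $z'$. They vanish on an open set near $z_\nu'$, and hence on the whole half disc. So $u$ maps a boundary arc into $V$. It is not constant on this arc, so a subarc is embedded in the smooth part of $V$. This is impossible, since the Lagrangians are arc-free.

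Now identify the interior of the disc with the strip $0<{\rm Im}\,z<1$, in such a way that the side $L_0$ is ${\rm Im}\,z=0$. By properness,
$$\beta(z)=\max\bigl\{|{\rm Im}\,z-{\rm Im}\,z'|\ \big|\ (z,z')\in C\bigr\}$$
is a bounded subharmonic function. Let $z$ tend to a boundary point $b$ such that $u(b)$ lies on only one of the Lagrangians. This holds for almost every $b$. Then every limit point of $z'$ is a boundary point with image $u(b)$, so it lies on the same side as $b$. Thus $\beta$ has boundary value zero almost everywhere, and so $\beta\equiv0$.

The holomorphic function $z'-z$ on $C$ is therefore real, and hence equal to a constant $a\neq0$. So $u(z+a)=u(z)$ on the whole strip. Since $u$ converges as ${\rm Re}\,z\to\infty$, it is constant. This is a contradiction.

\medskip\noindent{\bf Step 2:} {\it There is an injective point.}

The critical values of $\gamma$ and its two limits form a compact set of length zero. Choose an interval which $\gamma$ embeds into the complement of this set. If there is no injective point, then each value on this interval is also attained at a regular point outside it. By Baire's theorem there are then two disjoint intervals which $\gamma$ embeds onto the same arc.

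Choose holomorphic coordinates $(w_1,w')$ at a point of this arc such that $\rd w_1$ is nonzero along the arc. Near each of the two intervals, $u$ parametrizes the graph of a holomorphic function over one side of the projected arc in the $w_1$-plane. The two functions have the same values on the arc.

If they are defined on the same side, then they are equal by boundary uniqueness, which contradicts step~1. If they are defined on opposite sides, then by Morera's theorem they fit together to one holomorphic function. Its graph contains an arc of $L_0$, which is again impossible.
\QED

\Prof{lemma~\ref{lem T}}
Pairwise transversality and the absence of triple points are generic. In view of lemmas~\ref{lem arc} and \ref{lem inj}, it remains to show that generically all polygons with an injective point are regular. This follows from the Sard-Smale theorem and Taubes' passage from $\cC^q$ to $\cC^\infty$ (see \cite{Oh} and \cite[Ch.~3]{MS}), once we show that the linearized equation is surjective when $r\in\cR_k$ and $L_0$ are both allowed to vary.

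Its range is closed, since $D_u$ is Fredholm. An element of its annihilator is a decaying holomorphic section $\eta=\eta_0\,\rd z$ of $u^*T^*M\otimes K_S$, where the pairing with a $(0,1)$-form $\beta$ is ${\rm Re}\int_S\eta\wedge\beta$. It is smooth up to the boundary, and ${\rm Re}\,\eta(\xi)$ restricts to zero on $\pd S$ for $\xi$ tangent to the Lagrangians. Along the side $L_0$ we can thus write
$${\rm Re}\,\eta_0=\omega(\upsilon,\cdot),\qquad\upsilon(s)\in T_{\gamma(s)}L_0.$$

Every compactly supported Beltrami differential $\mu$ is the sum of a tangent vector to $\cR_k$ and a term $\db v$. Here $v$ is a vector field tangent to $\pd S$ which vanishes at the punctures, so it is bounded on the ends. Since $\rd u\circ\db v=D_u(\rd u(v))$, the section $\eta$ annihilates $\rd u\circ\mu$ for all $\mu$. Hence $\eta_0(\pd_su)\equiv0$. On the boundary this gives $\omega(\upsilon,J\gamma')=0$, so $\upsilon$ is orthogonal to $\gamma'$.

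Next, move $L_0$ by a function $f$, with velocity $X_f$. This adds to the range all $\db\xi$ with $\xi-X_f\in TL_0$ along this side. By Stokes' theorem,
$$\int_\R\rd f(\gamma(s))\,\upsilon(s)\,\rd s=0.$$
Near the image of an injective point, and away from the intersections of the Lagrangians, choose $f$ to vanish on $\gamma$ with arbitrary normal derivative. This shows that $\upsilon$ is parallel to $\gamma'$ on an interval. So $\upsilon=0$ there. Then $\eta$ vanishes on a boundary arc, and hence identically.
\QED

\end{document}
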